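\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\C{\mathbf{C}}
\newcommand\R{\mathbf{R}}
\newcommand\Q{\mathbf{Q}}
\newcommand\Z{\mathbf{Z}}
\newcommand\PP{\mathbf{P}}
\newcommand\eps{\varepsilon}
\newcommand\Xb{\overline{X}}
\newcommand\Cb{\overline{C}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Curves at infinity and variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D07, 14M35, 57K20}

\begin{abstract}
Take the semisimple local systems on a smooth quasi-projective variety
whose monodromy at infinity has eigenvalues in a fixed finite subset
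of the unit circle.  We prove that restriction to a collection of
curves with big total class is a finite morphism of character
varieties and detects variations of Hodge structure, even if the
curves lie entirely in the boundary.  For a mapping class group of
genus at least three, \emph{two} explicit free subgroups of rank two
suffice.
\end{abstract}

\maketitle

\section{Introduction}

Simpson \cite{simpson;higgs} characterized the semisimple local
systems on a projective manifold that underlie a variation of Hodge
structure as the fixed points of a circle action on the character
variety.  He deduced that this property can be tested on any
subvariety whose fundamental group surjects onto that of the ambient
space.  Mochizuki \cite{mochizuki;kobayashi,mochizuki;asymptotic}
extended the theory to quasi-projective manifolds.

Lasell \cite{lasell} and Lasell and Ramachandran
\cite{lasell-ramachandran} discovered that much less information is
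lost than one would expect when such a subvariety is replaced by its
normalization.  Deng and Liu \cite{deng-liu} generalized their work
to a quasi-finiteness theorem for character varieties of
quasi-projective manifolds.  These results concern subvarieties that
meet the manifold and carry a large part of its fundamental group.
However, on a moduli space of curves, as on many other open varieties,
the subvarieties on which a local system can actually be computed are
the small strata of the boundary.  They do not meet the variety, the
restrictions to them are defined only as nearby cycles, and
semisimplifying these discards the way they fit together.  The problem
is whether such data still control the local system.

In this paper we show that they do, under a purely numerical
hypothesis.  Let $X$ be the complement of a normal crossing divisor in
a projective manifold $\Xb$.  Let $C_1$, \dots, $C_m$ be curves in
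$\Xb$, inside or outside the boundary, such that no nonzero nef class
has degree zero on all of them.  Fix a finite subset of the unit
circle containing the eigenvalues of the monodromy at infinity.  Our
main result, Theorem \ref{theorem;main}, says that restriction to the
$C_i$ is a finite morphism of character varieties, and that a
semisimple local system underlies a variation of Hodge structure if
and only if its semisimplified restrictions do.  No assumption is made
on the fundamental groups of the curves, and their union need not be
connected.  In particular, on an affine manifold of dimension at least
two, a semisimple local system that is Hodge at infinity is Hodge.

For the mapping class group $\Mod_g$ of a closed surface of genus
$g\ge3$ the result takes a concrete form, in the spirit of
Grothendieck's two-level principle.  Let $a$ and $b$ be simple closed
curves that meet once, and let $x$ and $y$ be simple closed curves that
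meet twice in a four-holed sphere with connected complement.  Then every
trace function on the character variety of $\Mod_g$ is integral over
the ring generated by the traces of words in the Dehn twists $T_a^2$,
$T_b^2$ and of words in $T_x$, $T_y$.  Moreover, whether a semisimple
representation underlies a variation of Hodge structure on the moduli
space is decided by the two local systems on the thrice-punctured
sphere that these pairs define.  Hodge structures on particular
representations, those coming from modular categories, were
constructed by Godfard \cite{godfard}.  We do not determine in general
which representations satisfy our criterion.

The proof attaches a nef class to a local system and computes its
degree on a curve at infinity.  The class is that of the current formed
from the eigenvalues of the Higgs field, a device familiar from the
work of Zuo \cite{zuo} and Eyssidieux \cite{eyssidieux} on the
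Shafarevich conjecture.  The compatibility of harmonic bundles with
nearby cycles is due to Mochizuki \cite{mochizuki;asymptotic}, and it
is used systematically, along with a non-archimedean counterpart, by
Bakker, Brunebarbe and Tsimerman \cite{bbt}.  We give a short direct
proof of the part that we need.

Section \ref{section;harmonic} collects the necessary facts on
harmonic bundles.  Section \ref{section;restriction} contains the
restriction theorem, and Section \ref{section;mapping} its application
to mapping class groups.

\section{Harmonic bundles}\label{section;harmonic}

Fix an integer $N\ge1$.  For a finitely generated group $\Gamma$ let
$M(\Gamma)$ be the $\GL_N(\C)$-character variety of $\Gamma$.  It is an
affine variety, its points are the isomorphism classes of semisimple
representations, and its coordinate ring is generated by finitely many
of the functions $\rho\mapsto\tr\rho(\gamma)$.  For a connected variety
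$Z$ we put $M(Z)=M(\pi_1(Z))$.  Pulling back a representation along a
homomorphism and then semisimplifying defines a morphism of character
varieties.  By a \emph{variation} we mean a polarizable complex
variation of Hodge structure.

Let $\Xb$ be a connected projective manifold of dimension $n$, let $D$
be a normal crossing divisor, and let $X=\Xb\setminus D$.  Call
$\rho\in M(X)$ \emph{admissible} if its monodromy around each component
of $D$ has eigenvalues of modulus one.  For a finite subset $\Lambda$
of the unit circle, the representations for which these eigenvalues
all lie in $\Lambda$ form a closed subvariety $M_\Lambda(X)$.

A Hermitian metric $h$ on a flat bundle $(E,\nabla)$ determines a
decomposition $\nabla=\nabla_h+\theta+\theta^*$, where $\nabla_h$ is
unitary and $\theta$ is of type $(1,0)$.  The triple is a
\emph{harmonic bundle} if $\nabla_h^{0,1}$ is a holomorphic structure,
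$\theta$ is holomorphic, and $\theta\wedge\theta=0$.  The metric is
then an equivariant pluriharmonic map $f$ from the universal cover to
$\GL_N(\C)/\mathrm{U}(N)$, and $|df|$ is a constant multiple of
$|\theta|$.  For $|t|=1$ the connection
$$
\nabla_t=\nabla_h+t\theta+\bar t\theta^*
$$
is flat, and together with $h$ it is again a harmonic bundle.

The components of $\theta$ commute, so at each point the characteristic
polynomial factors as
$$
P=\det(\tau-\theta)=\prod_{j=1}^N(\tau-\phi_j).
$$
We call the covectors $\phi_j$ the \emph{eigenforms}.  A harmonic
bundle on $X$ is \emph{nilpotent at infinity} if the coefficients of
$P$ extend to holomorphic sections of the symmetric powers of
$\Omega^1_{\Xb}(\log D)$ and all eigenforms have residue zero along
$D$.  In the customary terminology it is tame and has nilpotent
residues.

\begin{theorem}[Simpson \cite{simpson;curves}, Mochizuki
\cite{mochizuki;kobayashi,mochizuki;asymptotic}]\label{theorem;correspondence}
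\begin{enumerate}
\item\label{item;existence}
Every admissible $\rho\in M(X)$ is the monodromy of a harmonic bundle
that is nilpotent at infinity, and this harmonic bundle is unique up to
isomorphism.  Conversely, the monodromy of such a harmonic bundle is
semisimple and admissible.
\item\label{item;circle}
Let $\rho^t$ be the monodromy of $\nabla_t$.  The eigenvalues of
$\rho^t$ around the components of $D$ do not depend on $t$.
\item\label{item;fixed}
$\rho$ underlies a variation if and only if $\rho^t=\rho$ in $M(X)$ for
all $t$.
\end{enumerate}
\end{theorem}

Part \eqref{item;circle}, and the fact that admissibility corresponds
to nilpotent residues, are read off from the table of local invariants
in \cite{simpson;curves}.  Note that $\rho^t$ depends continuously on
$t$, because $\nabla_t$ does.  We also need Simpson's basic estimate.

\begin{theorem}[\cite{simpson;curves,simpson;higgs}]\label{theorem;estimate}
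There is a constant $c$, depending only on $N$, with the following
property.  If the eigenvalues of $\theta(\partial/\partial z)$ for a
harmonic bundle on the disc $|z|<1$ are bounded by $A$, then
$|\theta(\partial/\partial z)|\le c(1+A)$ for $|z|\le\frac12$.
\end{theorem}

Restricting to complex lines we see that in any dimension a local bound
on $P$ gives a local bound on $\theta$.

For an admissible representation $\sigma$ on a smooth curve $C$ define
the \emph{spectral energy}
$$
e(\sigma)=\int_C\sum_ji\,\phi_j\wedge\bar\phi_j,
$$
where the $\phi_j$ are the eigenforms of the associated harmonic
bundle.  The next result is the usual energy comparison; we include a
proof because we need the bound to be uniform.

\begin{lemma}\label{lemma;energy}
The spectral energy is bounded on the admissible points of any compact
subset of $M(C)$.
\end{lemma}

\begin{proof}
By the Kempf-Ness theory of minimal vectors, the points of a compact
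subset of $M(C)$ can be represented by semisimple representations whose
values on a fixed set of generators lie in a compact subset of
$\GL_N(\C)$.  Let $\sigma$ be such a representation and assume it is
admissible.  We first construct a metric $h_0$ on the flat bundle whose
map $f_0$ has energy bounded independently of $\sigma$.

Parametrize each cusp by $x+iy$ with $x\in\R/\Z$ and $y\ge1$.  On the
compact part of $C$ we patch locally constant metrics by a partition
of unity, which costs a bounded amount of energy.  The monodromy around
a cusp is upper triangular in some unitary basis and has bounded norm.
Its eigenvalues lie on the unit circle and miss an arc of length
$2\pi/N$.  Cutting through the middle of this arc we obtain a bounded
upper triangular logarithm with imaginary diagonal.  Thus the cusp has
a frame $e_1$, \dots, $e_N$ in which $\nabla=d+B\,dx$, where $B$ is
constant, bounded and upper triangular with imaginary diagonal.
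Declare the vectors $y^{-j}e_j$ to be orthonormal.  In this frame the
entry $B_{jk}$ is multiplied by $y^{j-k}$, so the Hermitian part of the
connection form is $O(1/y)$, uniformly in $\sigma$.  It is therefore
square integrable with bounded norm.  Interpolating over $1\le y\le2$
produces $h_0$.

Now let $f$ be the harmonic map.  In a cusp its eigenforms decay
exponentially in $y$.  Theorem \ref{theorem;estimate}, applied on discs
of radius $y/2$, gives $|df|=O(1/y)$.  Hence the distance from $f$ to
$f_0$ is $O(\log y)$.  (These two estimates need not be uniform in
$\sigma$.)  Let $E_Y(s)$ be the energy, over the part of $C$ where
$y\le Y$, of the geodesic homotopy from $f$ to $f_0$.  The target has
nonpositive curvature, so $E_Y$ is convex.  Since $f$ is harmonic,
$E_Y'(0)$ is a boundary integral, and it is $O(Y^{-1}\log Y)$.  Letting
$Y\to\infty$ we find that the energy of $f$ is at most that of $f_0$.
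Finally $\sum_j|\phi_j|^2\le|\theta|^2$, so $e(\sigma)$ is at most a
constant times the energy of $f$.
\end{proof}

\section{The spectral class and the restriction theorem}
\label{section;restriction}

Let $\rho\in M(X)$ be admissible and let $P$ be the characteristic
polynomial of its harmonic bundle.  Inside the $N$-fold fibre product
of the vector bundle $\Omega^1_{\Xb}(\log D)$, the ordered tuples of
roots of $P$ form a variety that is finite and surjective over $\Xb$.
Choose a component that dominates $\Xb$, normalize it, and pass to a
Galois closure, with group $G$.  An equivariant resolution then gives a
projective manifold $Y$ with a generically finite map
$$
p\colon Y\to\Xb
$$
such that $p^{-1}(D)$ has normal crossings.  The eigenforms are now
sections $\phi_1$, \dots, $\phi_N$ of $p^*\Omega^1_{\Xb}(\log D)$.  They
are permuted by $G$, and $G$ acts transitively on the connected
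components of each fibre of $p$.

Near a point of $\Xb$ choose coordinates $(z_1,\dots,z_k,w_1,\dots,w_{n-k})$
in which $D$ is given by $z_1\cdots z_k=0$, and write
\begin{equation}\label{equation;eigenform}
\phi_j=\sum_ra_{jr}\frac{dz_r}{z_r}+\sum_lb_{jl}\,dw_l,
\end{equation}
where the coefficients are holomorphic functions on an open subset of
$Y$.

\begin{lemma}\label{lemma;holomorphic}
The form $a_{jr}\,dz_r/z_r$ is holomorphic on $Y$, and its pullback to
any connected manifold that maps into $\{z_r=0\}$ is zero.  In
particular each $\phi_j$ is a closed holomorphic $1$-form on $Y$, which
vanishes on every submanifold of a fibre of $p$.
\end{lemma}

\begin{proof}
Locally on $Y$ we have $z_r=u\prod_ey_e^{m_e}$, where $u$ is a unit,
the $y_e$ are coordinates and $m_e>0$.  The function $a_{jr}$ vanishes
where $z_r$ does, because the residues are zero.  It is therefore
divisible by $\prod_ey_e$.  Hence $a_{jr}\,dz_r/z_r$ is a holomorphic
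combination of the forms
$$
\Bigl(\prod_ey_e\Bigr)\frac{du}{u}\qquad\text{and}\qquad
\Bigl(\prod_{e'\ne e}y_{e'}\Bigr)dy_e.
$$
Each of these restricts to zero on each of the hyperplanes $y_e=0$,
which proves the first statement.  On a fibre of $p$ the $w_l$ are
constant, so \eqref{equation;eigenform} vanishes there.  Holomorphic
forms on a projective manifold are closed.
\end{proof}

Put $\vartheta=\sum_ji\,\phi_j\wedge\bar\phi_j$.  This is a smooth,
closed, semipositive form on $Y$.

\begin{lemma}\label{lemma;class}
There is a class $\Theta_\rho\in H^2(\Xb,\R)$ with
$p^*\Theta_\rho=[\vartheta]$.
\end{lemma}

\begin{proof}
Let $F$ be the fibre of $p$ over a point of $\Xb$.  By Lemma
\ref{lemma;holomorphic} the periods of $\phi_j$ on $F$ vanish, and $F$
is a deformation retract of a neighbourhood.  So over a small ball $B$
around the point there is a unique holomorphic function $f_j$ with
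$df_j=\phi_j$ and $f_j|_F=0$.  The function $\sum_j|f_j|^2$ is
$G$-invariant and constant on the connected components of the fibres of
$p$.  It therefore descends to a continuous function $u_B$ on $B$, and
$i\partial\bar\partial p^*u_B=\vartheta$.  On the overlap of two balls
$u_B-u_{B'}$ is continuous, and it is pluriharmonic where $p$ is
\'etale.  Hence it is pluriharmonic.  The currents
$i\partial\bar\partial u_B$ thus patch to a closed current with
continuous local potentials, whose pullback is $\vartheta$.  Let
$\Theta_\rho$ be its class.
\end{proof}

We call $\Theta_\rho$ the \emph{spectral class}.  Every curve in $\Xb$
is the image of a curve in $Y$, so $\Theta_\rho$ has nonnegative degree
on all curves.  Numerical and homological equivalence agree for
$1$-cycles with rational coefficients \cite{lieberman}.  Consequently
$\Theta_\rho$ defines a nef class in the real N\'eron-Severi space
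$N^1(\Xb)$.  If $\omega$ is a K\"ahler form in an ample class $H$, then
\begin{equation}\label{equation;mass}
\Theta_\rho\cdot H^{n-1}
=\int_X\sum_ji\,\phi_j\wedge\bar\phi_j\wedge\omega^{n-1}.
\end{equation}

Next we explain how to restrict a local system to a curve in the
boundary.  A \emph{stratum} $S$ is a connected component of the set of
points of $\Xb$ that lie on exactly $k$ local branches of $D$.  Let
$U_S$ be the normal bundle of $S$ with the $k$ hyperplanes tangent to
these branches removed from each fibre.  For $k=0$ this means $U_S=X$.
For $k>0$ let $\Xb'$ be the complement in $\Xb$ of
$\overline{S}\setminus S$.  Blow up $S\times\{0\}$ in $\Xb'\times\C$
and remove the proper transforms of $\Xb'\times\{0\}$ and
$D\times\C$.  The result is a smooth family
$$
\eps\colon\mathcal{X}\to\C
$$
with fibre $X$ over each $\eps\ne0$ and fibre $U_S$ over $0$.  Near the
special fibre it has coordinates $(\zeta,w,\eps)$, where
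$z_r=\eps\zeta_r$ and $\zeta_r\ne0$.  The flow of a lift of the real
vector field $\partial/\partial\operatorname{Re}\eps$ carries any given
compact subset of $U_S$ into the nearby fibres.  Since $U_S$ is the
interior of a compact manifold with boundary, this defines a
homomorphism $\pi_1(U_S)\to\pi_1(X)$, up to conjugation.  The pullback
of a local system along it is the usual local system of nearby cycles.

A \emph{test curve} is a smooth connected algebraic curve $C$ together
with a morphism $C\to U_S$ for some stratum $S$.  We write $\rho_C\in
M(C)$ for the semisimplified pullback of $\rho$.  The composite $C\to
S$ extends to a morphism from the smooth completion $\Cb$ to $\Xb$, and
we write $L\cdot C$ for the degree on $\Cb$ of a class $L$.  Every
irreducible curve in $\Xb$ is the image of some $\Cb$: a curve meets
one stratum in a dense open set, and on a smaller open set, after a
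finite covering if necessary, it lifts to $U_S$.

\begin{proposition}\label{proposition;specialization}
Let $\rho\in M(X)$ be admissible and let $C$ be a test curve.  Then
$\rho_C$ is admissible,
$$
e(\rho_C)=\Theta_\rho\cdot C,\qquad\text{and}\qquad
(\rho^t)_C=(\rho_C)^t\quad\text{for $|t|=1$.}
$$
\end{proposition}

\begin{proof}
We first construct a harmonic bundle on $U_S$.  For $k=0$ we take the
given one, so assume $k>0$.  On a fibre of $\mathcal{X}$ we have
$dz_r/z_r=d\zeta_r/\zeta_r$.  The coefficients of $P$ therefore extend
to holomorphic relative symmetric differentials across the special
fibre.  By \eqref{equation;eigenform} and the vanishing of the
residues, the roots of the resulting polynomial on $U_S$ are the forms
\begin{equation}\label{equation;limit}
\sum_lb_{jl}\,dw_l,
\end{equation}
which are pulled back from $S$.

By Theorem \ref{theorem;estimate} the Higgs fields on the fibres of
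$\mathcal{X}$ are bounded, uniformly as $\eps\to0$, near any compact
subset of $U_S$.  Use the flow to regard the pluriharmonic maps
$f_\eps$ on these fibres as maps on larger and larger subsets of the
universal cover of $U_S$.  Translate each $f_\eps$ by an element
$g_\eps\in\GL_N(\C)$ so that it sends a base point to the identity
coset.  The translated maps have locally bounded derivatives, and they
are harmonic for the Euclidean metric in the coordinates $(\zeta,w)$.
By elliptic estimates a subsequence converges, with all derivatives on
compact sets, to a pluriharmonic map.  The bound on the derivatives
also bounds $g_\eps\rho(\gamma)g_\eps^{-1}$ for each
$\gamma\in\pi_1(U_S)$.  Passing to a further subsequence we may assume
that these representations converge, and the limit map is equivariant
for their limit.

The unitary connection and the Higgs field are expressed in terms of
the map and its first derivatives, so they converge too.  We obtain a
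harmonic bundle on $U_S$ with eigenforms \eqref{equation;limit}.  For
every $t$, the monodromy of its connection $\nabla_t$ has the same
traces as the pullback of $\rho^t$ to $\pi_1(U_S)$.

Pull this harmonic bundle back to $C$.  Choose a finite covering
$\Cb'\to\Cb$ on which the map to $\Xb$ lifts to $Y$.  By Lemma
\ref{lemma;holomorphic}, the eigenforms of the pulled-back bundle
become on $\Cb'$ the restrictions of the holomorphic forms $\phi_j$.
Hence the bundle is nilpotent at infinity.  By Theorem
\ref{theorem;correspondence}\eqref{item;existence} its monodromy is
semisimple and admissible.  It has the same traces as $\rho_C$, so our
bundle is the harmonic bundle of $\rho_C$.  Comparing the traces for
$\nabla_t$ gives $(\rho^t)_C=(\rho_C)^t$.  If $d$ is the degree of
$\Cb'\to\Cb$, then by Lemma \ref{lemma;class}
$$
e(\rho_C)=\frac1d\int_{\Cb'}\vartheta=\Theta_\rho\cdot C.\qedhere
$$
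\end{proof}

Let us say that test curves $C_1$, \dots, $C_m$ are \emph{big} if zero
is the only nef class in $N^1(\Xb)$ that has degree zero on each of
them.  Equivalently, the sum of their classes lies in the interior of
the cone of curves.

\begin{theorem}[restriction theorem]\label{theorem;main}
Let $C_1$, \dots, $C_m$ be big test curves and let $\Lambda$ be a
finite subset of the unit circle.
\begin{enumerate}
\item\label{item;finite}
The restriction map
$$
M_\Lambda(X)\longrightarrow M(C_1)\times\cdots\times M(C_m)
$$
is a finite morphism.
\item\label{item;hodge}
An admissible $\rho\in M(X)$ underlies a variation if and only if each
$\rho_{C_i}$ does.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K\subset M_\Lambda(X)$ be the inverse image of a compact set.  By
Proposition \ref{proposition;specialization} and Lemma
\ref{lemma;energy} the numbers $\Theta_\rho\cdot C_i$ are bounded for
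$\rho\in K$.  The function $L\mapsto\sum_iL\cdot C_i$ is positive on
the nonzero points of the closed cone of nef classes, so the classes
$\Theta_\rho$ lie in a bounded subset of $N^1(\Xb)$.  By
\eqref{equation;mass} the integrals of $\sum_j|\phi_j|^2$ over $X$ are
bounded on $K$.

Let $v$ be a constant vector field on a coordinate polydisc in $X$, and
let $s_k$ be the $k$th coefficient of the characteristic polynomial of
$\theta(v)$.  The function $|s_k|^{2/k}$ is plurisubharmonic and is at
most a constant times $\sum_j|\phi_j|^2$.  The mean value inequality
therefore bounds $P$ on compact subsets of $X$, uniformly for $\rho\in
K$.  By Theorem \ref{theorem;estimate} the same is true of $\theta$.
Since $\nabla-\nabla_h=\theta+\theta^*$ and $\nabla_h$ is unitary, for
every loop $\gamma$ we have
$$
|\tr\rho(\gamma)|\le N\exp\int_\gamma|\theta+\theta^*|.
$$
Thus every trace function is bounded on the closed set $K$, and $K$ is
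compact.  A morphism of affine varieties that is proper in the
classical topology is finite, which proves \eqref{item;finite}.

For \eqref{item;hodge} choose $\Lambda$ with $\rho\in M_\Lambda(X)$.
By Theorem \ref{theorem;correspondence}\eqref{item;circle} all $\rho^t$
lie in $M_\Lambda(X)$.  Suppose each $\rho_{C_i}$ underlies a
variation.  Then
$$
(\rho^t)_{C_i}=(\rho_{C_i})^t=\rho_{C_i}
$$
by Proposition \ref{proposition;specialization} and Theorem
\ref{theorem;correspondence}\eqref{item;fixed}.  So $t\mapsto\rho^t$ is
a continuous map from the circle to a fibre of the restriction map.
The fibre is finite, the map is constant, and $\rho$ underlies a
variation.  Conversely, $\rho^t=\rho$ implies
$(\rho_{C_i})^t=\rho_{C_i}$.
\end{proof}

\begin{corollary}\label{corollary;affine}
Suppose that $n\ge2$ and that $D$ supports a big divisor, as is the
case if $X$ is affine.  Let $S$ range over the strata of codimension
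one.  Then $M_\Lambda(X)\to\prod_SM(U_S)$ is a finite morphism.  If
$\rho\in M(X)$ is admissible and the semisimplification of its pullback
to each $U_S$ underlies a variation, then $\rho$ underlies a variation.
\end{corollary}

\begin{proof}
Let $H$ be very ample.  Intersect each component $D_i$ of $D$ with
$n-2$ general members of $|H|$ and lift the resulting curve to a test
curve $C_i$.  By the theorem it is enough to show that these curves are
big.  Let $L$ be nef with $L\cdot D_i\cdot H^{n-2}=0$ for all $i$, and
let $B$ be a big divisor supported on $D$.  For small rational $c>0$
the class $B-cH$ is effective, so
$$
0=L\cdot B\cdot H^{n-2}\ge c\,L\cdot H^{n-1}.
$$
A nef class with $L\cdot H^{n-1}=0$ is numerically trivial.
\end{proof}

\begin{example}
The one-dimensional strata of $\overline{M}_{0,r}$ span its second
homology \cite{keel}, so they are big.  Hence an admissible semisimple
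local system on $M_{0,r}$ underlies a variation if and only if the
composition factors of its nearby cycles along these strata do.  Each
of these is a question about a local system on a thrice-punctured
sphere.
\end{example}

\begin{example}
Bigness cannot be omitted.  Let $X=A\times B$ be a product of
projective curves of positive genus and let $C=A\times\{b\}$.  Every
character pulled back from $B$ is trivial on $C$.  These characters
form a family of positive dimension, and only the unitary ones underlie
variations.
\end{example}

\section{Mapping class groups}\label{section;mapping}

Let $g\ge3$ and regard $\Mod_g$ as the fundamental group of the moduli
stack $\mathcal{M}_g$.  Choose curves $a$, $b$, $x$, $y$ as in the
introduction.  Let $C=\PP^1\setminus\{0,1,\infty\}$ and define
homomorphisms
$$
\iota_1,\ \iota_2\colon\pi_1(C)\longrightarrow\Mod_g
$$
by sending the standard loops around $0$ and $1$ to $T_a^2$, $T_b^2$,
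respectively to $T_x$, $T_y$.  For $\rho\in M(\Mod_g)$ let $\rho_1$,
$\rho_2\in M(C)$ be the semisimplifications of $\rho\circ\iota_1$ and
$\rho\circ\iota_2$.

We start by recalling why no hypothesis on eigenvalues is needed here.
(See \cite{bridson,aramayona-souto}.)

\begin{lemma}\label{lemma;twists}
There is a finite set of roots of unity, depending on $g$ and $N$,
which contains the eigenvalues of $\rho(T)$ for all $\rho\in
M(\Mod_g)$ and all Dehn twists $T$.
\end{lemma}

\begin{proof}
Cutting along the curve of $T$ leaves a component $\Sigma$ of genus at
least two.  The boundary twist $T$ is central in the mapping class
group of $\Sigma$, and this group has finite abelianization
\cite{korkmaz}.  Taking the determinant of its action on a generalized
eigenspace of $\rho(T)$ shows that the eigenvalue is a root of unity.
The characteristic polynomial of $\rho(T)$ thus takes only countably
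many values, so it is constant on each irreducible component of
$M(\Mod_g)$.  There are finitely many components and finitely many
conjugacy classes of twists.
\end{proof}

Define two morphisms $c_1$, $c_2\colon C\to\overline{\mathcal{M}}_g$ as
follows.  For $c_1$ attach a fixed smooth pointed curve of genus $g-1$
to the origin of the Legendre family of elliptic curves.  For $c_2$
attach a fixed smooth four-pointed curve of genus $g-3$ to the
universal family of four-pointed rational curves.

\begin{lemma}\label{lemma;nef}
A nef class on $\overline{M}_g$ that has degree zero on $c_1$ and $c_2$
is zero.
\end{lemma}

\begin{proof}
By \cite{arbarello-cornalba} we can write the class as
$$
L=\alpha\lambda-\sum_{0\le i\le g/2}\beta_i\delta_i.
$$
We use the intersection numbers of $L$ with the one-dimensional
boundary strata, which were computed by Faber \cite{faber}; see also
\cite[Theorem~2.1]{gkm}.  The degrees on $c_1$ and $c_2$ are positive
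multiples of $\alpha-12\beta_0+\beta_1$ and of $\beta_0$.  For each
$i\ge1$ there are further curves on which the degrees are positive
multiples of $\beta_i$ and of $2\beta_0-\beta_i$.  Since $L$ is nef,
$0\le\beta_i\le2\beta_0$.  Hence $L\cdot c_2=0$ forces all $\beta_i$ to
vanish, and then $L\cdot c_1=0$ forces $\alpha=0$.
\end{proof}

\begin{theorem}[two-level principle]\label{theorem;mapping}
Let $g\ge3$.
\begin{enumerate}
\item
The map $M(\Mod_g)\to M(C)\times M(C)$ which sends $\rho$ to
$(\rho_1,\rho_2)$ is a finite morphism.
\item
A semisimple representation $\rho$ of $\Mod_g$ underlies a variation on
$\mathcal{M}_g$ if and only if $\rho_1$ and $\rho_2$ underlie
variations on $C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Line bundles on $C$ are trivial, so we can choose a nowhere vanishing
smoothing parameter for each node of the family $c_i$.  This lifts
$c_i$ to the punctured normal bundle of its boundary stratum and gives
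a homomorphism $\pi_1(C)\to\Mod_g$.  Both families extend to families
of stable curves over $0$ and $1$.  By the Picard-Lefschetz formula,
for a suitable marking the loops around these points map to $T_a^2$,
$T_b^2$, respectively $T_x$, $T_y$, multiplied by powers of the twists
about the curves that correspond to the fixed nodes.  Multiplying the
smoothing parameters by functions $z^k(1-z)^l$ changes those powers by
arbitrary integers.  We may therefore assume that the homomorphism is
$\iota_i$.

By Looijenga's theorem \cite{looijenga} there is a projective manifold
$\Xb$ with a finite Galois map to $\overline{\mathcal{M}}_g$, which is
\'etale over $\mathcal{M}_g$ and is given along the boundary by
extracting roots of the smoothing parameters.  Let $X$ be the inverse
image of $\mathcal{M}_g$.  Then $\Gamma=\pi_1(X)$ has finite index in
$\Mod_g$, and the monodromies around the boundary components are powers
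of Dehn twists.  By Lemma \ref{lemma;twists} restriction to $\Gamma$
maps $M(\Mod_g)$ into $M_\Lambda(X)$ for a finite set $\Lambda$ of
roots of unity.

The induced maps on punctured normal bundles are finite and \'etale.
Pulling back the lifts of $c_1$ and $c_2$ we obtain a Galois-stable
finite collection of test curves $C'$ for $X$.  Each of them is a
finite \'etale covering of $C$, and $(\rho|_\Gamma)_{C'}$ is the
pullback of $\rho_1$ or $\rho_2$.

These curves are big.  Indeed, let $L$ be a nef class on $\Xb$ with
degree zero on all of them.  The sum of the Galois conjugates of $L$ is
the pullback of a nef class on $\overline{M}_g$ with degree zero on
$c_1$ and $c_2$, so it vanishes by Lemma \ref{lemma;nef}.  Each summand
is nef, and hence $L=0$.

Now let $(\rho_1,\rho_2)$ range over a compact set.  By Theorem
\ref{theorem;main}\eqref{item;finite}, $\rho|_\Gamma$ ranges over a
bounded set.  For $\gamma\in\Gamma$ the traces of $\gamma$, \dots,
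$\gamma^N$ are then bounded, and so are the eigenvalues of
$\rho(\gamma)$.  Every element of $\Mod_g$ has a power in $\Gamma$, so
all trace functions of $\rho$ are bounded.  The map is therefore
proper, which proves the first statement.

A semisimple local system underlies a variation if and only if its
pullback to a finite \'etale covering does.  This is because it is a
direct summand of the direct image of its pullback, and direct summands
of variations underlie variations \cite{deligne}.  Applying this to
$X\to\mathcal{M}_g$ and to the coverings $C'\to C$ reduces the second
statement to Theorem \ref{theorem;main}\eqref{item;hodge}.
\end{proof}

\begin{corollary}
Let $\rho$ be a semisimple representation of $\Mod_g$, where $g\ge3$.
\begin{enumerate}
\item
If $\rho_1$ and $\rho_2$ have algebraic traces, then $\rho$ is defined
over $\overline{\Q}$.
\item
If every irreducible summand of $\rho_1$ and $\rho_2$ is rigid in the
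sense of Katz, for instance if each has rank at most two, then $\rho$
is defined over $\overline{\Q}$ and underlies a variation.
\end{enumerate}
\end{corollary}

\begin{proof}
The map of Theorem \ref{theorem;mapping} is defined over $\Q$, and the
points of a finite fibre over an algebraic point are algebraic.  This
proves the first statement.  The local monodromies of $\rho_1$ and
$\rho_2$ are quasi-unipotent.  To see this at $\infty$, observe that
$T_xT_y$ is a product of powers of commuting twists by the lantern
relation, and that the same is true of $(T_a^2T_b^2)^2$ by the chain
relation.  An irreducible rigid local system with quasi-unipotent local
monodromy is defined over $\overline{\Q}$ and underlies a variation
\cite{katz,simpson;curves}.  The second statement now follows from the
first and from the theorem.
\end{proof}

Two questions remain.  Our argument is archimedean, so it does not show
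that the traces of $\rho$ are algebraic integers whenever those of
$\rho_1$ and $\rho_2$ are.  Nor does it decide whether $\rho_1$ can be
omitted from Theorem \ref{theorem;mapping}: the nef class $\lambda$ has
degree zero on $c_2$, so that curve is not big by itself.

\end{document}
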